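# Interpolation inequalities along abnormal geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Jacobian determinant inequality of Balogh, Kristály and Sipos from the Heisenberg groups to all step-two Carnot groups. More generally, we prove it on every complete real-analytic sub-Riemannian manifold whose distance is locally Lipschitz off the diagonal. Mass may travel along abnormal geodesics, and along a geodesic of rank $k$ the inequality holds with exponent $1/k$. For every smooth structure with such a distance, we deduce that $\mathrm{MCP}(0,N)$ is equivalent to the Brunn–Minkowski and Borell–Brascamp–Lieb inequalities with the same $N$.

## 1. Introduction

### Setting

Let $M$ be a connected smooth $n$-manifold with bracket-generating vector fields $X_1,\dots,X_m$ and a smooth positive measure $\mathfrak m$. The associated sub-Riemannian distance $d$ is assumed complete, and $c=d^2/2$. A *geodesic* is a constant-speed minimizing curve on $[0,1]$. We write $Z_t(A,B)$ for the set of points $\gamma_t$, where $\gamma$ is a geodesic from $A$ to $B$. All intervals have positive length.

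Let $\pi:T^*M\to M$ be the projection and $\Phi_s$ the Hamiltonian flow of $\frac12\sum_i\langle\lambda,X_i\rangle^2$. An *extremal* $\lambda_s=\Phi_s(\lambda_0)$ has projection $\gamma_s=\pi(\lambda_s)$ and control $u_i(s)=\langle\lambda_s,X_i\rangle$. Let $P_{\sigma,s}$ be the local flow of $\sum_i u_iX_i$ from time $\sigma$ to time $s$. Then $\lambda_\sigma=P_{\sigma,s}^*\lambda_s$. For an interval $I$, put
$$E_s(I)=\operatorname{span}\{(P_{\sigma,s})_*X_i(\gamma_\sigma):\sigma\in I,\ 1\le i\le m\},\qquad E_s=E_s([0,1]).$$
The dimension of $E_s(I)$ is the *rank* of the extremal on $I$. It is the rank of the differential of the endpoint map, so $\gamma|_I$ is abnormal exactly when the rank is less than $n$.

A pair $(x,y)$ with $x\ne y$ is *smooth* if it is joined by a unique geodesic, and this geodesic is $\pi\Phi_s(\lambda_0)$ for a regular point $\lambda_0$ of $\pi\Phi_1|_{T_x^*M}$. Smooth pairs form an open dense set, on which $\lambda_0$ depends smoothly on the pair [BR, §2.3]. At a smooth pair, the *distortion coefficient* $\beta_t(x,y)$ is the $\mathfrak m$-Jacobian of $Z_t(x,\cdot)$ at $y$. We extend it to $M\times M$ by
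$$\underline\beta_t(x,y)=\liminf_{\text{smooth }(x',y')\to(x,y)}\beta_t(x',y').$$

Throughout, $\mu_0=\rho_0\mathfrak m$ and $\mu_1=\rho_1\mathfrak m$ are compactly supported probability measures. An *optimal plan* $\Pi$ is a probability measure on geodesics whose endpoints form a $c$-optimal coupling of $\mu_0$ and $\mu_1$. The law of $\gamma_t$ under $\Pi$ is $\mu_t$, and its density, if it exists, is $\rho_t$.

### Previous results

The inequality in question is
$$\frac1{\rho_t(\gamma_t)^{1/n}}\ \ge\ \left(\frac{\underline\beta_{1-t}(\gamma_1,\gamma_0)}{\rho_0(\gamma_0)}\right)^{1/n}+\left(\frac{\underline\beta_t(\gamma_0,\gamma_1)}{\rho_1(\gamma_1)}\right)^{1/n}\qquad\text{for }\Pi\text{-a.e. }\gamma.\tag{1}$$
It is a Jacobian determinant inequality, since $\rho_0(\gamma_0)/\rho_s(\gamma_s)$ is the Jacobian of the transport map at time $s$.

Cordero-Erausquin, McCann and Schmuckenschläger [CMS] proved it on Riemannian manifolds. Balogh, Kristály and Sipos proved it on Heisenberg groups [BKS1], and then on Carnot groups of corank one [BKS2]. Barilari and Rizzi [BR] proved it for *ideal* structures, that is, those without nonconstant abnormal geodesics. For these they deduced the equivalence of the measure contraction property with the Brunn–Minkowski inequality. They also obtained the latter inequality for generalized H-type groups. Lin [Li] recently treated ideal sub-Finsler structures.

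The non-ideal case in [BKS2] relies on a splitting into an ideal factor and a Euclidean factor. Barilari and Rizzi pose the inclusion of general abnormal minimizers as an open problem. The difficulty is that Kantorovich potentials need not be semiconcave, so Alexandrov's theorem cannot be used to differentiate the transport map.

Badreddine and Rifford [BaR] proved that every step-two Carnot group satisfies $\mathrm{MCP}(0,N)$ for some $N$. The same holds for Lipschitz Carnot groups and for compact analytic step-two manifolds. This bounds $\mathfrak m(Z_t(A,B))$ below by each of $(1-t)^N\mathfrak m(A)$ and $t^N\mathfrak m(B)$. Averaging the $n$-th roots gives inequality (3) below, but only with $N+n$ in place of $N$.

### New results

We use two hypotheses.

- **(L)** The distance $d$ is locally Lipschitz in charts off the diagonal.
- **(R)** Each nonconstant extremal has the same rank on all intervals.

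Condition (L) holds in step two, and more generally when no nonconstant geodesic satisfies the Goh condition [AL]. It is the standard hypothesis under which the Monge problem is known to be well posed [AL, FR]. Condition (R) holds for all real-analytic structures, because $\sigma\mapsto(P_{\sigma,s})_*X_i(\gamma_\sigma)$ is then analytic. Ideal structures satisfy both conditions.

We now define distortion coefficients for a possibly abnormal extremal. Let $D_{\sigma,s}$ be the differential of $\pi\Phi_{s-\sigma}|_{T^*_{\gamma_\sigma}M}$ at $\lambda_\sigma$. It vanishes on the annihilator of $E_\sigma$ and takes values in $E_s$ (see §2), so we regard it as a map $E_\sigma^*\to E_s$.

Fix $t\in(0,1)$ and suppose that $D_{0,1}$ and $D_{1,0}$ are invertible. For $i=0,1$, let $b_i$ be the $\mathfrak m$-Jacobian of any linear map $T_{\gamma_i}M\to T_{\gamma_t}M$ that equals $D_{1-i,t}D_{1-i,i}^{-1}$ on $E_i$ and equals $(P_{i,t})_*$ modulo $E_t$. At a smooth pair, $b_0=\beta_{1-t}(\gamma_1,\gamma_0)$ and $b_1=\beta_t(\gamma_0,\gamma_1)$.

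**Theorem 1.** *Assume (L) and (R). The optimal plan $\Pi$ is unique, and every $\mu_t$ is absolutely continuous. Fix $t\in(0,1)$.*

*(a) For $\Pi$-a.e. constant $\gamma$, we have $\rho_0(\gamma_0)=\rho_t(\gamma_t)=\rho_1(\gamma_1)$.*

*(b) $\Pi$-almost every nonconstant $\gamma$ is the projection of the extremal starting at $df_0(\gamma_0)$, where $f_0$ is the Kantorovich potential of §3. Its maps $D_{\sigma,s}$ are invertible for distinct $\sigma,s\in[0,1]$. If $k\le n$ is its rank, then*
$$\frac1{\rho_t(\gamma_t)^{1/k}}\ \ge\ \left(\frac{b_0}{\rho_0(\gamma_0)}\right)^{1/k}+\left(\frac{b_1}{\rho_1(\gamma_1)}\right)^{1/k}.\tag{2}$$

*(c) Inequality (1) holds.*

The uniqueness of $\Pi$ is known [AL, FR]. The new content is in (b) and (c). The next result removes (R) under a curvature bound.

**Theorem 2.** *If $\underline\beta_t>0$ on $M\times M$ for every $t\in(0,1)$, then (R) holds.*

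Let $M_t^p(a,b)=((1-t)a^p+tb^p)^{1/p}$, with the usual limiting cases and with value $0$ when $ab=0$.

**Corollary 3.** *Assume only (L), and let $N\ge1$. The following statements, each required for all $t\in(0,1)$, are equivalent.*

1. *$\mathrm{MCP}(0,N)$: $\mathfrak m(Z_t(x,B))\ge t^N\mathfrak m(B)$ for every point $x$ and compact set $B$.*
2. *$\beta_t\ge t^N$ at all smooth pairs.*
3. *For all $\mu_0,\mu_1$, the measure $\mu_t$ is absolutely continuous and, $\Pi$-almost everywhere,*
$$\rho_t(\gamma_t)^{-1/n}\ge(1-t)^{N/n}\rho_0(\gamma_0)^{-1/n}+t^{N/n}\rho_1(\gamma_1)^{-1/n}.$$
4. *Let $p\in[-1/n,\infty]$, and let $g_0,g_1,h\ge0$ be integrable Borel functions with $h(z)\ge M_t^p\big((1-t)^{n-N}g_0(x),\,t^{n-N}g_1(y)\big)$ whenever $z\in Z_t(x,y)$. Then $\int h\ge M_t^{p/(1+np)}(\int g_0,\int g_1)$.*
5. *For all nonempty compact sets $A,B$,*
$$\mathfrak m(Z_t(A,B))^{1/n}\ge(1-t)^{N/n}\mathfrak m(A)^{1/n}+t^{N/n}\mathfrak m(B)^{1/n}.\tag{3}$$

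*In particular, by [BaR], all five hold on every step-two Carnot group when $N$ is its curvature exponent, the least $N$ for which $\mathrm{MCP}(0,N)$ holds. All five fail for every smaller $N$.*

**Examples and scope.** For ideal structures $k=n$, and (2) is the inequality of [BKS1, BR].

On a step-two group with Lie algebra $\mathfrak g_1\oplus\mathfrak g_2$, the rank is $\dim\mathfrak g_1+\dim[\mathfrak p,\mathfrak g_1]$, where $\mathfrak p\subset\mathfrak g_1$ is the span of the values of the control. Right translation by a nonzero horizontal element is an optimal map, because the projection to $\mathfrak g_1$ is 1-Lipschitz. On the free group with $m\ge3$ generators, it moves all the mass along geodesics of rank $2m-1<n=m(m+1)/2$. So abnormal geodesics cannot be discarded as a null set.

We make no claim about (1) when (L) fails, as it does for the Martinet and Engel structures. The measure contraction property also fails in those two examples [BoR].

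**Method.** We never differentiate the transport map. Instead, we prove an anisotropic version of Mather's shortening lemma [V, Ch. 8]. It shows that the boxes of size $r$ along $E_t$ and size $r^2$ across $E_t$ form a differentiation basis. We then blow up in these boxes. The limiting potential is $C^{1,1}$ and independent of the transverse variables, so the limiting transport is triangular. A triangular Jacobian appears in the split case in [BKS2]. As in [CMS, BR], the last step is Minkowski's determinant inequality.

## 2. Standard facts and Jacobi fields

We use three known facts.

- **(F1)** If $g$ is differentiable at $x$ and $g+c(\cdot,y)$ has a local minimum at $x$, then $s\mapsto\pi\Phi_s(dg(x))$ is the only geodesic from $x$ to $y$ [RT, Prop. 2].
- **(F2)** For every $x$ and almost every $\lambda_0\in T_x^*M$, the extremal $\Phi_s(\lambda_0)$ is nonconstant and has rank $n$ on every interval containing $0$. Indeed, the ample covectors contain a nonempty Zariski-open set [ABR, §5.2].
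- **(F3)** Given a nonconstant extremal and a time, there is an interval around that time on which this extremal, and every nearby one, projects to the unique minimizer between its endpoints. This is the local minimality theorem [ABB, Ch. 4]. Its proof by calibration is locally uniform in the covector.

Fix an extremal $\lambda$ and a time $\tau$. Choose a chart around $\gamma_\tau$ in which $\mathfrak m$ is Lebesgue measure. Let $j_s$ be the $\mathfrak m$-Jacobian of $P_{\tau,s}$ at $\gamma_\tau$. Let $Y(s,x)$ be the matrix with columns $((P_{s,\tau})_*X_i)(\gamma_\tau+x)$.

A nearby extremal $\lambda'$ has *moving coordinates*
$$x(s)=P_{s,\tau}(\gamma'_s)-\gamma_\tau,\qquad q(s)=P_{\tau,s}^*\lambda'_s-\lambda_\tau.$$
Put $v=u'-u$. By variation of constants, Hamilton's equations become
$$v=Y(s,x)^T(\lambda_\tau+q)-Y(s,0)^T\lambda_\tau,\qquad \dot x=Y(s,x)v,\qquad \dot q=-\big[\partial_x\big(Y^T(\lambda_\tau+q)\big)\big]^Tv.\tag{4}$$
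With $B(s)=Y(s,0)$ and $A(s)=\partial_x(Y^T\lambda_\tau)(s,0)$, the linearization is
$$v=B^Tq+Ax,\qquad\dot x=Bv,\qquad\dot q=-A^Tv.\tag{5}$$

Let $E=E_\tau$ and $k=\dim E$. Write $x=(e,w)$ and $q=(a,\theta)$ in the splitting $E\oplus E^\perp$. The columns of $B(s)$ lie in $E$. Hence $w$ is constant in (5), and $\theta$ does not affect the other variables.

For $w=0$, the pair $(e,a)$ solves the *reduced system*, which is (5) on $E\times E$ with $A$ restricted to $E$. In these coordinates $D_{\sigma,s}$ sends $a(\sigma)$ to $e(s)$, for solutions with $e(\sigma)=0$. This justifies the definition in §1 and gives
$$b_i=\frac{j_t\,|\det D_{1-i,t}|}{j_i\,|\det D_{1-i,i}|}.\tag{6}$$

Call a square matrix solution $(V_s,W_s)$ of the full or reduced system *admissible* if $V^TW$ is symmetric and $V_s$ is invertible for all $s\in[0,1]$. For such a solution, set
$$J_s=j_s|\det V_s|,\qquad G_{\sigma,s}=\int_\sigma^sV^{-1}BB^TV^{-T}.$$

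**Lemma 4.** *For $\sigma<s$, the rank of $G_{\sigma,s}$ is the rank of $\lambda$ on $[\sigma,s]$. For the reduced system, which is the full one if $k=n$, we have $D_{\sigma,s}=V_sG_{\sigma,s}V_\sigma^T$ and*
$$b_0=\frac{J_t\det G_{t,1}}{J_0\det G_{0,1}},\qquad b_1=\frac{J_t\det G_{0,t}}{J_1\det G_{0,1}},\qquad (b_0J_0)^{1/k}+(b_1J_1)^{1/k}\le J_t^{1/k}.\tag{7}$$

*Proof.* A vector $\xi$ lies in $\ker G_{\sigma,s}$ exactly when $\eta=V^{-T}\xi$ satisfies $B^T\eta=0$ on $[\sigma,s]$. The columns of $\dot V$ lie in the image of $B$, so in that case $\dot\eta=-V^{-T}\dot V^T\eta=0$. Conversely, if $\eta$ is constant and $B^T\eta=0$ on $[\sigma,s]$, then $V^T\eta$ is constant there. So the kernel is isomorphic to the annihilator of $E_\tau([\sigma,s])$, which proves the first claim.

The formula for $D_{\sigma,s}$ is the classical reduction of order. For every solution $(e,a)$, the Wronskian $V^Ta-W^Te$ is constant. Using the symmetry of $V^TW$, we get
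$$\frac d{ds}(V^{-1}e)=V^{-1}BB^T(a-WV^{-1}e)=V^{-1}BB^TV^{-T}(V^Ta-W^Te).$$
Integrating from $e(\sigma)=0$ gives the formula. Now (6) gives the two identities in (7). The inequality is Minkowski's determinant inequality for the positive semidefinite matrices in $G_{0,1}=G_{0,t}+G_{t,1}$. ∎

## 3. Potentials

In §§3–5 we assume (L) and (R). Let $K_i=\operatorname{supp}\mu_i$. Kantorovich duality [V, Thm. 5.10] gives a continuous function $\psi$ on $K_1$ with the following property. If
$$f_0(x)=\max_{y\in K_1}\big(\psi(y)-c(x,y)\big),$$
then every optimal plan is concentrated on the set $\Gamma$ of geodesics from $K_0$ to $K_1$ with $\psi(\gamma_1)-f_0(\gamma_0)=c(\gamma_0,\gamma_1)$.

For $0<s<1$, let $f_s(z)=\min_{x\in M}(f_0(x)+c(x,z)/s)$. The function being minimized is coercive, locally uniformly in $(s,z)$. The inequality $c(x,y)/(a+b)\le c(x,z)/a+c(z,y)/b$ gives
$$f_s(z)-f_\sigma(x)\le\frac{c(x,z)}{s-\sigma}\quad(0\le\sigma<s<1),\qquad f_s(\gamma_s)=f_0(\gamma_0)+s\,c(\gamma_0,\gamma_1)\quad(\gamma\in\Gamma).\tag{8}$$
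Thus the increment of $f$ along a horizontal curve is at most its action $\frac12\int|u|^2$, with equality along $\Gamma$.

Part (a) of the next lemma is essentially [FR, Thm. 3.2]. We include a proof for completeness.

**Lemma 5.** *There is a Borel set $\Gamma_*\subset\Gamma$ of full $\Pi$-measure with the following properties.*

*(a) Each $\gamma\in\Gamma_*$ is the only element of $\Gamma$ starting at $\gamma_0$, and the only one ending at $\gamma_1$. If it is nonconstant, then $f_0$ is differentiable at $\gamma_0$ and $\gamma_s=\pi\Phi_s(df_0(\gamma_0))$.*

*(b) For each $s$, the map $\gamma\mapsto\gamma_s$ is injective on $\Gamma_*$.*

*(c) If $\gamma\in\Gamma_*$ is nonconstant and $0<s<1$, then $f_{s'}$ is Lipschitz in a chart near $\gamma_s$, uniformly for $s'$ near $s$.*

*Proof.* (a) Suppose $y=x$ is not a maximizer in the definition of $f_0(x)$. Then the maximizers for nearby points stay away from $x$, so $f_0$ is Lipschitz near $x$ by (L). Rademacher's theorem and (F1) give the claim for almost every such starting point.

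Now consider points $x$ at which $y=x$ is a maximizer. The function $f_0$ is locally $d$-Lipschitz, so its derivatives $X_if_0$ along the flows of the $X_i$ exist almost everywhere. At our points they vanish, since $f_0(x')\ge f_0(x)-c(x',x)$.

Suppose there is also a maximizer $y\ne x$. Choose $O$ in a fixed countable basis with $y\in O$ and $x\notin\overline O$, and set $g=\max_{y'\in K_1\cap\overline O}(\psi(y')-c(\cdot,y'))$. This function is locally Lipschitz off $\overline O$, so after discarding a null set we may assume it is differentiable at $x$. Since $g\le f_0$ with equality at $x$, all $X_ig(x)$ vanish. By (F1) the geodesic from $x$ to $y$ is constant, a contradiction.

For endpoints, apply the same argument to $y\mapsto\max_{x\in K_0}(-f_0(x)-c(x,y))$.

(b) Suppose $\gamma_s=\gamma'_s$ with $0<s<1$. By (8), the concatenation of $\gamma|_{[0,s]}$ and $\gamma'|_{[s,1]}$ has action $\psi(\gamma'_1)-f_0(\gamma_0)\le c(\gamma_0,\gamma'_1)$. So it belongs to $\Gamma$, and by (a) it equals both $\gamma$ and $\gamma'$.

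(c) If $x=\gamma_s$ were a minimizer for $f_s(\gamma_s)$, then
$$\frac{c(\gamma_s,\gamma_1)}{1-s}=\psi(\gamma_1)-f_0(\gamma_s)\le c(\gamma_s,\gamma_1),$$
which is impossible. Hence for $(s',z)$ near $(s,\gamma_s)$, all minimizers lie in a fixed compact set that avoids $\gamma_s$. Now apply (L). ∎

By (a), the plan $\Pi$ is unique. By (b), the time-$s$ marginal of the restriction of $\Pi$ to a Borel subset of $\Gamma_*$ is the restriction of $\mu_s$ to the image of that subset. In particular, all the $\mu_s$ agree on the set of points occupied by the constant curves of $\Gamma_*$. This proves Theorem 1(a), once $\mu_t$ is known to be absolutely continuous.

## 4. Anisotropic boxes

Give each nonconstant $\gamma\in\Gamma_*$ the extremal $\lambda_s=\Phi_s(df_0(\gamma_0))$. By Lusin's theorem, almost all these curves are covered by countably many compact sets $\mathcal K\subset\Gamma_*$ with the following properties:

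- the extremal $\lambda$ and the positive numbers $\rho_0(\gamma_0)$, $\rho_1(\gamma_1)$ depend continuously on $\gamma\in\mathcal K$;
- the rank is a constant $k$ on $\mathcal K$;
- all curves of $\mathcal K$ lie in one chart in which $\mathfrak m$ is Lebesgue measure, and the moving coordinates of each are defined along all the others.

For the last property, take $\mathcal K$ of small diameter. A smooth embedded arc has a neighbourhood diffeomorphic to a cube, and integrating the density in one coordinate makes $\mathfrak m$ Lebesgue measure.

Fix such a $\mathcal K$, and let $\nu_s$ be the time-$s$ marginal of $\Pi|_{\mathcal K}$. Fix $\delta\in(0,1/2)$ and put $I=[\delta,1-\delta]$. In this section, constants and smallness thresholds depend only on $\mathcal K$ and $\delta$.

For $\gamma\in\mathcal K$ and $x=(e,w)\in E_s\oplus E_s^\perp$, define
$$\|x\|_{\gamma,s}=\max(|e|,|w|^{1/2}),\qquad Q_s(\gamma,r)=\gamma_s+\{x:\|x\|_{\gamma,s}\le r\}.$$
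The volume of $Q_s(\gamma,r)$ is a fixed multiple of $r^{2n-k}$. Since $(P_{\sigma,s})_*E_\sigma=E_s$, Taylor's formula gives, for small $r$,
$$P_{\sigma,s}(Q_\sigma(\gamma,r))\subset Q_s(\gamma,Cr).\tag{9}$$

For each fixed interval $I'\subset[0,1]$, there is $c_{I'}>0$ such that
$$\int_{I'}\sum_i\langle a,(P_{\sigma,s})_*X_i(\gamma_\sigma)\rangle^2\,d\sigma\ge c_{I'}|a|^2\qquad(\gamma\in\mathcal K,\ s\in[0,1],\ a\in E_s).\tag{10}$$
Indeed, this quadratic form is continuous in $(\gamma,s)$, and by (R) it has kernel $E_s^\perp$ and constant rank $k$.

By duality, every $e\in E_s$ can be written as
$$e=\int_{I'}\sum_iv_i(\sigma)(P_{\sigma,s})_*X_i(\gamma_\sigma)\,d\sigma,\qquad\|v\|_\infty\le C_{I'}|e|.\tag{11}$$
For this $v$ we have $\int_{I'}u\cdot v=\langle\lambda_s,e\rangle$.

**Lemma 6.** *For $\gamma\in\mathcal K$, $s\in I$ and small $x$,*
$$|f_s(\gamma_s+x)-f_s(\gamma_s)-\langle\lambda_s,x\rangle|\le C\|x\|_{\gamma,s}^2.$$

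*Proof.* Write $x=(e,w)$, and take $v$ from (11) with $I'=[0,\delta]$, extended by zero. The trajectory with control $u+v$ starting at $\gamma_0$ reaches a point $z=\gamma_s+e+O(|e|^2)$ at time $s$. Its action exceeds that of $\gamma|_{[0,s]}$ by $\langle\lambda_s,e\rangle+O(|e|^2)$. By (8),
$$f_s(z)\le f_s(\gamma_s)+\langle\lambda_s,e\rangle+C|e|^2.$$
By Lemma 5(c) and compactness, $f_s$ is uniformly Lipschitz near $\gamma_s$. Since $|z-\gamma_s-x|\le C(|e|^2+|w|)$, the upper bound follows.

For the lower bound, represent $-e$ by (11) with $I'=[1-\delta,1-\delta/2]$. Take the trajectory with control $u+v$ that ends at $\gamma_{1-\delta/2}$. At time $s$ it is at a point $z=\gamma_s+e+O(|e|^2)$, and its action on $[s,1-\delta/2]$ exceeds that of $\gamma$ by $-\langle\lambda_s,e\rangle+O(|e|^2)$. So (8) gives $f_s(z)\ge f_s(\gamma_s)+\langle\lambda_s,e\rangle-C|e|^2$, and we conclude as before. ∎

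Primes will denote the objects attached to a second curve $\gamma'\in\mathcal K$.

**Lemma 7.** *Let $\tau\in I$ and $\gamma'_\tau\in Q_\tau(\gamma,r)$, with $r$ small. In the moving coordinates of $\gamma$ based at $\tau$,*
$$|e(s)|+|a(s)|+|v(s)|\le Cr,\qquad|w(s)|\le Cr^2\qquad(0\le s\le1).$$
*Moreover, $\gamma'_s\in Q_s(\gamma,Cr)$ for all $s\in[0,1]$, and the largest angle between $E_\tau$ and $E'_\tau$ is at most $Cr$.*

*Proof.* Suppose first that $s\in I$ and $\gamma'_s\in Q_s(\gamma,\varepsilon)$, with $\varepsilon>0$ small. Put $z=\gamma'_s+\varepsilon X_i(\gamma'_s)$. Since $X_i(\gamma'_s)\in E'_s$, Lemma 6 for $\gamma'$ gives
$$f_s(z)-f_s(\gamma'_s)=\varepsilon u'_i(s)+O(\varepsilon^2).$$
Also $X_i(\gamma'_s)=X_i(\gamma_s)+O(\varepsilon)$, so $z\in Q_s(\gamma,C\varepsilon)$. Lemma 6 for $\gamma$, applied at $z$ and at $\gamma'_s$, gives
$$f_s(z)-f_s(\gamma'_s)=\varepsilon u_i(s)+O(\varepsilon^2).$$
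Hence $|v(s)|\le C\varepsilon$. By (9), this says that $|v|^2\le C\omega$ on $I$ wherever $\omega=|e|^2+|w|$ is small.

The covectors are bounded and the columns of $Y(s,0)$ lie in $E_\tau$. Therefore (4) gives, on all of $[0,1]$,
$$v=B^Ta+O(|x|),\qquad|\dot x|+|\dot q|\le C|v|,\qquad|\dot w|\le C|x||v|.\tag{12}$$
Thus $|\dot\omega|\le C\omega$ on $I$ as long as $\omega$ is small. Since $\omega(\tau)\le2r^2$, Gronwall's lemma and continuity give $\omega\le Cr^2$ and $|v|\le Cr$ throughout $I$.

By (12), it follows that $|B(s)^Ta(\tau)|\le Cr$ for $s\in I$. Then (10) gives $|a(\tau)|\le Cr$. On all of $[0,1]$ we have $|v|\le C(|a|+|x|)$, so Gronwall's lemma now gives $|x|+|a|+|v|\le Cr$ on $[0,1]$. The last estimate in (12) yields $|w|\le Cr^2$, and (9) gives the inclusion.

Finally, the initial points and controls of $\gamma$ and $\gamma'$ differ by $O(r)$. By Lipschitz dependence for ODEs, the vectors spanning $E_\tau$ and $E'_\tau$ also differ by $O(r)$. By (11), each unit vector of either space is within $Cr$ of the other space. ∎

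**Lemma 8.** *Let $\tau\in I$ and $Z=\{\gamma_\tau:\gamma\in\mathcal K\}$.*

*(a) We have $\nu_\tau\le C\mathfrak m$.*

*(b) If $g$ is integrable on a neighbourhood of $Z$, then for almost every $\gamma_\tau\in Z$, the average of $|g-g(\gamma_\tau)|$ over $Q_\tau(\gamma,r)$ tends to $0$ as $r\to0$.*

*Proof.* We first show that, for small $r$,
$$Q_\tau(\gamma,r)\cap Q_\tau(\gamma',r)\ne\emptyset\quad\Longrightarrow\quad Q_\tau(\gamma',r)\subset Q_\tau(\gamma,Cr).\tag{13}$$
If the boxes meet, then $|\gamma'_\tau-\gamma_\tau|\le4r$, so $R=\|\gamma'_\tau-\gamma_\tau\|_{\gamma,\tau}$ is small. By Lemma 7, the angle between $E_\tau$ and $E'_\tau$ is at most $CR$. Passing through a common point of the boxes, we see that the $E_\tau^\perp$-component of $\gamma'_\tau-\gamma_\tau$ is at most $2r^2+CRr$. Hence $R^2\le C(r^2+Rr)$, so $R\le Cr$. The angle is then at most $Cr$, and (13) follows.

By (13), the usual Vitali selection applies. Every family of small boxes has a countable disjoint subfamily whose boxes, with radii multiplied by a fixed constant, cover the original family. This gives the weak $(1,1)$ inequality on $Z$ for the maximal function over small centred boxes. Approximation by continuous functions then gives (b).

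The measure $\nu_0$ has bounded density. So Lemma 7 gives
$$\nu_\tau(Q_\tau(\gamma,r))\le\nu_0(Q_0(\gamma,Cr))\le Cr^{2n-k}.$$
Given an open set $O$, apply the Vitali selection to small boxes centred in $Z\cap O$ and contained in $O$. This yields $\nu_\tau(O)\le C\mathfrak m(O)$, which proves (a). ∎

Since $\delta$ and $\mathcal K$ were arbitrary, every $\mu_t$ is absolutely continuous.

## 5. The blow-up: proof of Theorem 1(b)

Fix $t\in(0,1)$, choose $\delta$ with $t\in I$, and let $Z=\{\gamma_t:\gamma\in\mathcal K\}$. Then $\nu_t=\rho_t\mathbf 1_Z\mathfrak m$, and $f_t$ is locally Lipschitz near $Z$. By Lemma 8, for $\Pi$-a.e. $\gamma\in\mathcal K$ the point $z=\gamma_t$ has the following properties:

- $0<\rho_t(z)<\infty$, and $f_t$ is differentiable at $z$;
- $z$ is a Lebesgue point, in the sense of Lemma 8(b), of both $df_t$ and $\rho_t\mathbf 1_Z$.

Fix such a $\gamma$. By (8), $f_t\circ P_{0,t}-f_0\le\frac12\int_0^t|u|^2$ near $\gamma_0$, with equality at $\gamma_0$. Differentiating gives $df_t(z)=\lambda_t$.

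Use moving coordinates based at $\tau=t$, and write $E=E_t$. Define
$$\Delta_r(e,w)=(re,r^2w),\qquad Z^r=\Delta_r^{-1}(Z-z),\qquad U_r(x)=\frac{f_t(z+\Delta_rx)-f_t(z)-\langle\lambda_t,\Delta_rx\rangle}{r^2}.$$
We denote Lebesgue measure by $|\cdot|$. The Lebesgue point properties give, as $r\to0$,
$$\partial_wU_r\to0\ \text{ in }L^1_{\rm loc},\qquad r^{k-2n}\,\nu_t(z+\Delta_rR)\to\rho_t(z)|R|\tag{14}$$
for every bounded Borel set $R$. In particular, $\operatorname{dist}(\cdot,Z^r)\to0$ locally uniformly.

**Step 1: the limiting potential.** Let $x\in Z^r$ range over a bounded set. Let $\gamma'\in\mathcal K$ be the curve with $\gamma'_t=z+\Delta_rx$, and write $\lambda'_t-\lambda_t=(r\hat a,\theta)$. By Lemma 7, $\hat a$ is bounded, and $E'_t$ is the graph of a linear map $rL:E\to E^\perp$ with $L$ bounded. Moreover $\theta\to0$ uniformly, because $\gamma'\mapsto\gamma'_t$ is a homeomorphism from $\mathcal K$ to $Z$ and $\lambda'$ is continuous on $\mathcal K$.

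The vector $\Delta_r(h,l)$ is within $r^2|l-Lh|$ of $E'_t$. So for bounded $(h,l)\in E\oplus E^\perp$ and small $r$, Lemma 6 for $\gamma'$ gives
$$\big|U_r(x+(h,l))-U_r(x)-\langle\hat a,h\rangle-\langle\theta,l\rangle\big|\le C\big(|h|^2+r^2|l|^2+|l-Lh|\big).\tag{15}$$
Here $C$ does not depend on the bounded sets.

We have $U_r(0)=0$, and $Z^r$ becomes dense. Thus (15) shows that on each bounded set, $U_r$ is Lipschitz with a uniform constant, up to an additive error $o(1)$. By the Arzelà–Ascoli argument, $U_r\to U$ locally uniformly along some sequence $r\to0$, with $U$ continuous. We keep this sequence from now on. By (14), $U$ depends only on $e$.

Let $x_r\in Z^r$ converge to $(e,w)$; every point is such a limit. Along a subsequence, $\hat a\to\bar a$ and $L\to\bar L$. Taking $l=\bar Lh$ in (15) and passing to the limit, we get
$$|U(e+h)-U(e)-\langle\bar a,h\rangle|\le C|h|^2\qquad(h\in E).$$
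Therefore $U\in C^{1,1}(E)$ and $\bar a=\nabla U(e)$. Since this identifies every subsequential limit,
$$\hat a\to\nabla U(e)\quad\text{whenever }Z^r\ni x_r\to(e,w).\tag{16}$$

**Step 2: the limiting transport.** For the curves $\gamma'$ above, rescale the moving coordinates:
$$\hat e(s)=e(s)/r,\qquad\hat w(s)=w(s)/r^2,\qquad\hat a(s)=a(s)/r,\qquad\hat v(s)=v(s)/r.$$
These are bounded on $[0,1]$ by Lemma 7. Also $\theta(s)\to0$ uniformly, since $\dot\theta=O(r)$. Taylor expansion of (4) gives, uniformly on $[0,1]$,
$$\hat v=B^T\hat a+A\hat e+o(1),\qquad\dot{\hat e}=B\hat v+o(1),\qquad\dot{\hat a}=-(A|_E)^T\hat v+o(1),$$
$$\dot{\hat w}=\operatorname{pr}_{E^\perp}\big(\partial_xY(s,0)[\hat e]\,\hat v\big)+o(1).$$
By (16) and Gronwall's lemma, if $x_r\to(e,w)$, then
$$(\hat e(s),\hat w(s))\to F_s(e,w):=(T_s(e),\,w+g_s(e)).\tag{17}$$
Here $T_s(e)$ is the position at time $s$ of the solution of the reduced system with data $(e,\nabla U(e))$ at time $t$, and $g_s(e)$ is a quadratic polynomial in $(e,\nabla U(e))$. So $F_s$ is locally Lipschitz, with Jacobian $|\det dT_s(e)|$ almost everywhere. Since (17) holds along every convergent sequence $x_r$, it is uniform on bounded parts of $Z^r$.

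**Step 3: comparison of volumes.** Put $\kappa_0=\rho_0(\gamma_0)$ and $\kappa_1=\rho_1(\gamma_1)$. For $0<s<1$, Lemma 8(a) gives constants $\kappa_s$, locally bounded on $(0,1)$, with $\nu_s\le\kappa_s\mathfrak m$. For each $s\in[0,1]$, the density of $\nu_s$ is then at most $\kappa_s+o(1)$ on shrinking neighbourhoods of $\gamma_s$. For $s=0,1$ this follows from the continuity of $\rho_s(\gamma'_s)$ on $\mathcal K$ and Lemma 5(b).

Let $R$ be the product of a closed ball in $E$ and a unit cube in $E^\perp$. Let $O$ be a bounded open neighbourhood of $F_s(R)$. By (17), for small $r$ in our sequence,
$$\nu_t(z+\Delta_rR)\le\nu_s\big(P_{t,s}(z+\Delta_rO)\big)\le(\kappa_sj_s+o(1))\,r^{2n-k}|O|.$$
Use (14), shrink $O$ to $F_s(R)$, and apply the area formula. This gives
$$\rho_t(z)|R|\le\kappa_sj_s|F_s(R)|\le\kappa_sj_s\int_R|\det dT_s(e)|\,de\,dw.$$
The ball was arbitrary. Hence we can choose $e\in E$ at which $\nabla U$ is differentiable, with symmetric derivative $S$, and at which
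$$j_s|\det dT_s(e)|\ge\rho_t(z)/\kappa_s\qquad\text{for all rational }s\in[0,1].\tag{18}$$

**Step 4: conclusion.** Let $(V,W)$ solve the reduced system with $(V_t,W_t)=(\mathrm{Id},S)$. Then $V_s=dT_s(e)$, and $V^TW$ is symmetric because the Wronskian is constant. By (18), continuity in $s$ and the local boundedness of $\kappa_s$, the matrix $V_s$ is invertible for every $s\in[0,1]$. So $(V,W)$ is admissible, and
$$J_t=1,\qquad J_0\ge\frac{\rho_t(\gamma_t)}{\rho_0(\gamma_0)},\qquad J_1\ge\frac{\rho_t(\gamma_t)}{\rho_1(\gamma_1)}.\tag{19}$$
By Lemma 4 and (R), every $D_{\sigma,s}$ with $\sigma\ne s$ is invertible. Inserting (19) into (7) gives (2). ∎

## 6. Approximation by smooth pairs

**Lemma 9.** *Suppose $g$ is differentiable at $x$ and $g+c(\cdot,y)$ has a local minimum at $x$. Then $dg(x)$ is a limit of covectors whose extremals are nonconstant, have rank $n$ on $[0,1]$, and project to the unique geodesic between their endpoints.*

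*Proof.* Take a chart with $x=0$, put $p=dg(0)$, and fix $\varepsilon>0$. For some small $r<\varepsilon$,
$$c(x',y)+\langle p,x'\rangle\ge c(0,y)-\varepsilon r/4\qquad\text{when }|x'|=r.$$
So for each $|\xi|<\varepsilon/4$, the function
$$x'\mapsto c(x',y)+\langle p+\xi,x'\rangle+\varepsilon|x'|^2/r$$
attains its minimum over $\{|x'|\le r\}$ at an interior point $x_\xi$. By (F1), there is a unique geodesic from $x_\xi$ to $y$, generated by the covector $p_\xi=p+\xi+2\varepsilon x_\xi/r$. Note that $|p_\xi-p|<3\varepsilon$.

Let $\eta_\xi=\Phi_1(x_\xi,p_\xi)\in T_y^*M$. Then $\xi=p_\xi-p-2\varepsilon x_\xi/r$ is the image of $\eta_\xi$ under a fixed smooth map. The vectors $\xi$ fill a ball, so the covectors $\eta_\xi$ do not form a null set. By (F2), one of them gives a nonconstant extremal of rank $n$. ∎

**Proof of Theorem 1(c).** Let $\gamma$ and $S$ be as in §5. Consider the solution $(\tilde V,\tilde W)$ of the full system (5) with data $(\mathrm{Id},S\oplus0)$ at time $t$. The matrix $\tilde V_s$ equals $V_s$ on $E$ and induces the identity modulo $E$. So this solution is admissible and has the same numbers $J_s$.

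Apply Lemma 9 with $g=f_0$, $x=\gamma_0$ and $y=\gamma_1$. We obtain extremals $\lambda^j\to\lambda$ of rank $n$. Along each, solve (5) with the same matrix data at time $t$. By continuous dependence, these solutions are admissible for large $j$, and $J^j_s\to J_s>0$.

By Lemma 4, $D^j_{0,1}$ is invertible. So $(\gamma^j_0,\gamma^j_1)$ is a smooth pair, and (7) reads
$$\big(\beta_{1-t}(\gamma^j_1,\gamma^j_0)J^j_0\big)^{1/n}+\big(\beta_t(\gamma^j_0,\gamma^j_1)J^j_1\big)^{1/n}\le1.$$
Taking lower limits and using (19) gives (1).

For a constant curve at $x$, use the same argument with $g=0$, $y=x$ and $\lambda=0$. Then $A=0$, and $(\mathrm{Id},0)$ is an admissible solution of the full system with $J_s\equiv1$. We obtain $\underline\beta_{1-t}(x,x)^{1/n}+\underline\beta_t(x,x)^{1/n}\le1$. Together with part (a), this gives (1). ∎

**Proof of Theorem 2.** Fix a nonconstant extremal $\lambda$ and a time $\tau$. Choose an interval $I$ around $\tau$ so short that (F3) applies and the solution of the full system (5) with data $(\mathrm{Id},0)$ at $\tau$ has $V_s$ invertible on $I$.

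Take any three distinct times in $I$. After an affine change of time and a rescaling of $\lambda$, we may call them $0<t<1$. By (F2) at the point $\gamma_t$, there are extremals $\lambda^j\to\lambda$ of rank $n$ on $[0,1]$. For large $j$ they carry admissible solutions converging to the one along $\lambda$. By (F3) and Lemma 4, their endpoints form smooth pairs.

The hypothesis and (7) give $\kappa>0$ such that, for large $j$,
$$\det G^j_{0,t}\ge\kappa\det G^j_{0,1},\qquad\det G^j_{t,1}\ge\kappa\det G^j_{0,1}.$$
The eigenvalues of $G^j_{0,t}$ relative to $G^j_{0,1}$ lie in $[0,1]$, and their product is at least $\kappa$. Hence
$$\kappa G^j_{0,1}\le G^j_{0,t}\le G^j_{0,1},$$
and likewise for $G^j_{t,1}$. These inequalities pass to the limit. By Lemma 4, $\lambda$ has the same rank on $[0,t]$, $[t,1]$ and $[0,1]$.

The three times were arbitrary, so $E_s(I')=E_s(I)$ for every subinterval $I'\subset I$. Covering any compact interval by finitely many overlapping intervals of this kind gives (R). ∎

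Mietton and Rizzi [MR] showed that the branching of normal geodesics corresponds to jumps of the rank. Theorem 2 shows that a measure contraction property excludes such jumps.

**Proof of Corollary 3.**

*1 ⇒ 2.* At a smooth pair $(x,y)$, apply statement 1 and the area formula to small closed balls around $y$.

*2 ⇒ 3.* We have $\underline\beta_t\ge t^N$ everywhere. Theorem 2 gives (R), so Theorem 1(c) applies.

*3 ⇒ 4.* This is the argument of [CMS]. By truncation, we may assume that the $g_i$ have compact support and integrals $m_i>0$. Put $\rho_i=g_i/m_i$. Statement 3 says that
$$\frac1{\rho_t(\gamma_t)}\ge M_t^{1/n}\left(\frac{(1-t)^{N-n}m_0}{g_0(\gamma_0)},\ \frac{t^{N-n}m_1}{g_1(\gamma_1)}\right).$$
Hölder's inequality for means [G, Lemma 10.1] states that $M_t^p(a,b)\,M_t^{1/n}(a',b')\ge M_t^{p/(1+np)}(aa',bb')$. Therefore
$$\int h\,d\mathfrak m\ge\int\frac{h(\gamma_t)}{\rho_t(\gamma_t)}\,d\Pi(\gamma)\ge M_t^{p/(1+np)}(m_0,m_1).$$

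*4 ⇒ 5.* For sets of positive measure, take $p=\infty$, $g_0=(1-t)^{N-n}\mathbf 1_A$, $g_1=t^{N-n}\mathbf 1_B$ and $h=\mathbf 1_{Z_t(A,B)}$. In general, apply this to the closed $\varepsilon$-neighbourhoods of $A$ and $B$. Their intermediate sets are compact and decrease to $Z_t(A,B)$ as $\varepsilon\to0$.

*5 ⇒ 1.* Take $A=\{x\}$. ∎
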